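\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\tm}{\times}
\newcommand{\al}{\alpha}
\newcommand{\bt}{\beta}
\newcommand{\gm}{\gamma}
\newcommand{\dl}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\zt}{\zeta}
\newcommand{\kp}{\kappa}
\newcommand{\lm}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\sg}{\sigma}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\arccot}{\operatorname{arccot}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
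\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Differential transcendence of uniformization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}\label{sec-intro}

Let $X$ be a compact Riemann surface of genus $g$ with $m$ points removed, where $2g-2+m>0$. There are two classical ways to specify $X$ by finitely many numbers. One can regard it as an algebraic curve and give the coefficients of its equation, or one can regard it as a quotient of the hyperbolic plane and give some traces in the corresponding Fuchsian group. By the uniformization theorem, either set of numbers determines the other. The search for a formula that passes between them goes back to Poincar\'e's accessory parameter problem. It has produced exact answers for isolated surfaces, as well as numerical methods and series expansions; see~\cite{bo,busi,zz}, for example.

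Strickland~\cite{st} met this problem while trying to make explicit all the structure carried by a surface of genus two in $S^3$. His surface belongs to a family of algebraic curves $PX(a)$ and also to a family of hyperbolic surfaces $HX(b)$. He computed $a$ as a function of $b$ to high accuracy, but an extensive search for a closed form found nothing. We will show that this failure was inevitable, and that the same holds for the general surface of any type with moduli. In the latter case we will find all the algebraic differential equations that uniformization satisfies.

To state the results we need three definitions.

\begin{definition}\label{defn-T}
Fix $g$ and $m$ such that the number $d=3g-3+m$ is positive. Let $\Sigma$ be an oriented surface of genus $g$ with $m$ punctures, with fundamental group $\Pi$ and Teichm\"uller space $\CT$.
\begin{itemize}
\item[(a)] We choose algebraically independent rational functions $z_1,\dotsc,z_d$ on the moduli space $\mathcal{M}_{g,m}$, and regard them as meromorphic functions on $\CT$. They are holomorphic local coordinates on an open set $\CT^\circ$, whose complement is a proper analytic subset. We write $\partial^I$ for a monomial in the $2d$ operators $\partial_i=\partial/\partial z_i$ and $\ov{\partial}_i=\partial/\partial\ov{z}_i$.
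\item[(b)] For $\al\in\Pi$ we let $u_\al\colon\CT\to\R$ be the square of the trace of $\al$ in the Fuchsian group. Thus $u_\al=4\cosh^2(\ell_\al/2)$, where $\ell_\al$ is the geodesic length function.
\end{itemize}
\end{definition}

For example, if $g=0$ then we can put the punctures at $z_1,\dotsc,z_d,0,1,\infty$.

\begin{definition}\label{defn-P}
Let $\CP$ be the polynomial ring over $\C$ in the $z_i$, the $\ov{z}_i$, and symbols $U_{\al,I}$. For $P\in\CP$ and a family of functions $f=(f_\al)_{\al\in\Pi}$ on an open subset of $\CT^\circ$, we write $P[f]$ for the result of substituting $\partial^If_\al$ for $U_{\al,I}$. We put
\[ \CI=\{P\in\CP \mid P[u]=0\}. \]
\end{definition}

Thus $\CI$ consists of all algebraic differential equations that relate the hyperbolic description to the algebraic one. Some of these are just trace identities. There is one further known source. Wolpert showed that the Weil--Petersson form $\om$ can be written in terms of hyperbolic geometry alone, as $\sum_kd\ell_k\wedge d\tau_k$ in Fenchel--Nielsen coordinates. On the other hand, $\om$ is a K\"ahler form, and this is a statement about the coordinates $z_i$.

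\begin{definition}\label{defn-admissible}
Let $\Omega\subseteq\CT^\circ$ be open. A real analytic local diffeomorphism $G\colon\Omega\to\CT$ is \emph{admissible} if $G^*\om$ is a K\"ahler form for the given complex structure on $\Omega$.
\end{definition}

Admissible maps are plentiful: when $d=1$, every real analytic local diffeomorphism that preserves orientation is admissible. In Theorem~\ref{thm-main}, Corollaries~\ref{cor-independent} and~\ref{cor-accessory}, and Theorem~\ref{thm-cromulent} we will prove the following.
\begin{itemize}
\item If $P[u]=0$, then $P[u\circ G]=0$ for every admissible $G$. In other words, the K\"ahler property accounts for every algebraic differential equation that uniformization satisfies.
\item No nonconstant length function $\ell_\al$ satisfies any nontrivial algebraic partial differential equation over $\C(z,\ov{z})$. The same holds for every local K\"ahler potential of the Weil--Petersson metric, and for Poincar\'e's accessory parameters.
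\item In Strickland's family, the function $b\mapsto a$ satisfies no nontrivial algebraic differential equation.
\end{itemize}
In Section~\ref{sec-closed} we explain why the second statement rules out a very large class of formulae. The third statement needs its own proof, because a function can become simpler when it is restricted to a curve. That proof also gives an explicit asymptotic formula at one end of Strickland's graph.

We have not found these statements in the literature. Their prototypes are the theorems of H\"older~\cite{ho} on the gamma function and of Ostrowski~\cite{os} on Dirichlet series. The functional transcendence theorems in~\cite{bcfn,cfn} concern the uniformizing map of a fixed surface, rather than the dependence on moduli. Dumas and Kent~\cite{duke} proved that Bers slices are Zariski dense in the character variety, which is a related statement without derivatives. The closest method that we know is that of Cantat and Loray~\cite{calo}. Following Casale, they use the mapping class group to show that the Galois groupoid of the sixth Painlev\'e equation is, with known exceptions, the whole symplectic pseudogroup.

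Our argument runs as follows. Simultaneous uniformization extends $u$ to $\CT\tm\ov{\CT}$. A Dehn twist along $\gm$, applied to the second factor only, fixes the algebraic coordinates and so preserves every equation in $\CI$. Using the limit studied by Kerckhoff and Thurston~\cite{keth}, we interpolate between the powers of this twist. This gives an infinitesimal symmetry of $\CI$, namely the $(0,1)$ part of the Hamiltonian vector field of $\ell_\gm^2$. We then show that the functions $\ell_\gm^2$ satisfy no common linear differential equation, so $\ell_\gm^2$ can be replaced by an arbitrary function.

All our results are about functions on families. They say nothing about the arithmetic of individual values, such as the parameters of Strickland's surface $EX^*$.

\section{General theory}\label{sec-general}

\subsection{Recollections on Teichm\"uller space}

By a \emph{simple curve} we mean an isotopy class of simple closed curves on $\Sigma$ that bound neither a disc nor a once-punctured disc. We use the following known facts.
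\begin{itemize}
\item[(T1)] The functions $u_\al$ are real analytic, and near any point of $\CT$ some $2d$ of them are local coordinates. The function $u_\al$ is nonconstant unless $\al$ is conjugate to a power of a loop around a puncture, or is trivial.
\item[(T2)] The form $\om$ is a real analytic K\"ahler form. Suitably normalised, it is carried by Fenchel--Nielsen coordinates to the standard symplectic form on $(0,\infty)^d\tm\R^d$. In particular, the twist flow along a simple curve $\gm$ is, up to sign, the Hamiltonian flow of $\ell_\gm$~\cite{wo1,wo2}.
\item[(T3)] The Poisson bracket $\{u_\al,u_\bt\}$ is a finite linear combination, with constant coefficients, of the functions $u_\dl$.
\item[(T4)] For each $x\in\CT$, the positive multiples of the covectors $d\ell_\gm(x)$, with $\gm$ simple, are dense in the real cotangent space at $x$.
\end{itemize}
Fact~(T3) comes from the formula of Wolpert and Goldman~\cite{wo1,go}. This expresses the bracket of two traces $t_\al$ and $t_\bt$ as a constant times $\sum_p\pm(t_{\al_p\bt_p}-t_{\al_p\bt_p^{-1}})$, summed over the points where the curves cross. We multiply by $4t_\al t_\bt$ and use $t_\al t_\bt=t_{\al_p\bt_p}+t_{\al_p\bt_p^{-1}}$. Fact~(T4) follows from~\cite[Theorem 5.1]{th}, which says that $\lm\mapsto d\log\ell_\lm(x)$ embeds the space of projective measured laminations as a convex sphere around the origin. Simple curves are dense in that space.

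\subsection{Recollections on quasi-Fuchsian groups}

Let $\CX$ be the space of conjugacy classes of nonelementary homomorphisms $\Pi\to PSL_2(\C)$ that send the loops around the punctures to parabolic elements. This is a complex manifold of dimension $2d$. Let $\ov{\CT}$ be $\CT$ with the conjugate complex structure. Simultaneous uniformization~\cite{be1} identifies $\CT\tm\ov{\CT}$ biholomorphically with the open set of quasi-Fuchsian representations in $\CX$. The Fuchsian representations form the diagonal, and the mapping class group acts diagonally. We will make this identification silently, and write $\pr_1$ and $\pr_2$ for the two projections.

It follows that $u_\al$ extends holomorphically to $\CT\tm\ov{\CT}$. We extend $z_i$ as a function of the first factor, and $\ov{z}_i$ as a function of the second. For $P\in\CI$, the identity $P[u]=0$ then holds on all of $\CT^\circ\tm\ov{\CT}{}^\circ$. Note that the extended functions $z_i$ and $\ov{z}_i$ are unchanged if we apply a Dehn twist to just one factor.

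Now let $\gm$ be a simple curve. It is loxodromic in every quasi-Fuchsian group, and $\CT\tm\ov{\CT}$ is simply connected. Thus $\ell_\gm$ also extends holomorphically, as a logarithm of the multiplier, with positive real part. The next result is a form of Bers's inequality~\cite{be2,mc}. We give the proof because the branch of the logarithm will matter.

\begin{lemma}\label{lem-bers}
For all $(x,y)\in\CT\tm\ov{\CT}$ we have $\Re(1/\ell_\gm(x,y))\geq 1/(2\ell_\gm(x))$.
\end{lemma}
\begin{proof}
Put $l=\ell_\gm(x)$, and normalise the Fuchsian group of $x$ so that $\gm$ acts as multiplication by $e^l$. The group at $(x,y)$ is obtained by conjugating with a quasiconformal map $f$ that fixes $0$, $1$ and $\infty$ and is conformal on the upper half-plane. Write $f(e^w)=e^{F(w)}$. Then $F(w+2\pi i)=F(w)+2\pi i$, and $F(w+l)=F(w)+\lm$ for some constant $\lm$. By scaling the Beltrami coefficient of $f$ to zero, we see that $\lm=\ell_\gm(x,y)$.

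Now $F$ embeds the annulus $\{0<\Im w<\pi\}/l\Z$, of modulus $\pi/l$, conformally in the torus $\C/(2\pi i\Z+\lm\Z)$. The torus has area $2\pi\Re\lm$, and every curve homotopic to the core of the annulus has length at least $|\lm|$. Thus $\pi/l\leq 2\pi\Re(\lm)/|\lm|^2$.
\end{proof}

\begin{lemma}\label{lem-extend}
Fix $x\in\CT$. Any sequence of the form $\rho_n=(x,y_n)$ has a subsequence with the following properties.
\begin{itemize}
\item[(a)] It converges in $\CX$ to a discrete and faithful representation $\rho_\infty$.
\item[(b)] There is a holomorphic map $q_1$ from a neighbourhood of $\rho_\infty$ to $\CT$ such that, for all large $n$, we have $q_1=\pr_1$ near $\rho_n$.
\end{itemize}
The same holds with the two factors exchanged, giving a map $q_2$ to $\ov{\CT}$.
\end{lemma}
\begin{proof}
Let $\mathcal{S}\to\CT$ be the bundle of projective structures that differ from the Fuchsian one by a quadratic differential with at most simple poles at the punctures. One component of the domain of discontinuity gives a continuous map $s\colon\CT\tm\ov{\CT}\to\mathcal{S}$, such that $s(\rho)$ lies over $\pr_1(\rho)$ and has holonomy $\rho$. By the Kraus--Nehari bound, the points $s(\rho_n)$ lie in a compact subset of the fibre over $x$. We can thus assume that they converge to a point $s_\infty$. Its holonomy $\rho_\infty$ is discrete and faithful by Chuckrow's theorem~\cite{be2,ch}.

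The holonomy map is a local biholomorphism from a neighbourhood of $s_\infty$ to $\CX$. This is proved in~\cite{he,hu} for $m=0$, and follows from~\cite{lu} for $m>0$. Let $q_1$ be its local inverse, followed by the projection to $\CT$. For large $n$ the local inverse agrees with $s$ near $\rho_n$, which proves~(b).
\end{proof}

\subsection{Twisting}\label{sec-twist}

Fix a simple curve $\gm$. If it separates $\Sigma$, then $\Pi$ is an amalgamated product $\Pi_0*_{\langle\gm\rangle}\Pi_1$. Otherwise $\Pi$ is generated by a subgroup $\Pi_0$ and an element $\tau$, subject to a relation $\tau\gm\tau^{-1}=\gm'\in\Pi_0$. The groups $\Pi_0$ and $\Pi_1$ are free and nonabelian.

\begin{definition}\label{defn-twist}
Let $\rho$ be quasi-Fuchsian. Let $\xi(\rho)$ be the traceless matrix with eigenvalues $\pm\ell_\gm(\rho)/2$ whose exponential represents $\rho(\gm)$. For $s\in\C$ we define a representation $\Phi_s\rho$, which agrees with $\rho$ on $\Pi_0$, as follows. In the separating case it is $e^{s\xi}\rho e^{-s\xi}$ on $\Pi_1$. In the nonseparating case it sends $\tau$ to $\rho(\tau)e^{s\xi}$.
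\end{definition}

The map $\Phi_1$ is the action of a Dehn twist along $\gm$, which we call $T$. For small $s$, the maps $\Phi_s$ form the local flow of a holomorphic vector field $V$ on $\CT\tm\ov{\CT}$. We write $V=V'+V''$, where $V'$ is tangent to the first factor and $V''$ is tangent to the second.

\begin{remark}\label{rem-hamiltonian}
If $\rho$ is Fuchsian and $s$ is real, then $\Phi_s\rho$ is the Fenchel--Nielsen twist of $\rho$ through a distance $s\,\ell_\gm(\rho)$. Thus, by~(T2), the restriction of $V$ to the diagonal is a nonzero constant times the Hamiltonian vector field of $\ell_\gm^2$. The restrictions of $V'$ and $V''$ are its parts of type $(1,0)$ and $(0,1)$.
\end{remark}

\begin{remark}\label{rem-parabolic}
Suppose instead that $\rho$ is close to a representation $\rho_\infty\in\CX$ for which $\rho_\infty(\gm)$ is parabolic. Represent $\rho(\gm)$ by a matrix $M\in SL_2(\C)$ with trace $2\cosh(\lm/2)$, where $\lm$ is small. Then
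\[ \Lambda(\rho)=\lm^2 \qquad\text{and}\qquad
   \xi(\rho)=\frac{\lm/2}{\sinh(\lm/2)}\cdot\frac{M-M^{-1}}{2} \]
are holomorphic functions of $\rho$, and $\xi(\rho_\infty)\neq 0$. We can thus define $\Phi_s\rho$ as before, and it is holomorphic in $(s,\rho)$. At quasi-Fuchsian points where $\ell_\gm$ is small, this agrees with Definition~\ref{defn-twist}, and $\Lambda=\ell_\gm^2$. At such points we also have
\begin{equation}\label{eq-period}
 \Phi_{s+2\pi ik/\ell_\gm(\rho)}\,\rho=\Phi_s\rho \qquad (k\in\Z),
\end{equation}
because $\exp(2\pi ik\,\xi/\ell_\gm)=\pm 1$.
\end{remark}

\section{Dehn twists}\label{sec-dehn}

\subsection{Interpolation}

\begin{definition}
For $P\in\CP$ and a vector field $Y$, we put
\[ \dl_YP[f]=\frac{d}{d\ep}P[f+\ep\,Yf]\Big|_{\ep=0}
   =\sum_{\al,I}\frac{\partial P}{\partial U_{\al,I}}[f]\;\partial^I(Yf_\al). \]
\end{definition}

\begin{proposition}\label{prop-symmetry}
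Let $\gm$ be a simple curve, with $V'$ and $V''$ as in Section~\ref{sec-twist}. Then for all $P\in\CI$ we have
\[ \dl_{V'}P[u]=\dl_{V''}P[u]=0. \]
\end{proposition}

The proof needs one preparatory lemma. This describes the limit considered in~\cite{keth}, and part~(c) is a version of Thurston's Dehn filling equation.

\begin{lemma}\label{lem-limit}
Fix $(x,y)\in\CT\tm\ov{\CT}$, and put
\[ \rho_n=(x,T^ny),\qquad \rho'_n=(T^{-n}x,y)=\Phi_{-n}\rho_n,\qquad \lm_n=\ell_\gm(\rho_n). \]
As $n\to\infty$ through a suitable subsequence, the following hold.
\begin{itemize}
\item[(a)] The points $\rho_n$ and $\rho'_n$ converge to limits $\rho_\infty$ and $\rho'_\infty$, as in Lemma~\ref{lem-extend}.
\item[(b)] We have $\lm_n\to 0$, and $\rho_\infty(\gm)$ is parabolic.
\item[(c)] There is an integer $k\neq 0$ such that the numbers $\zt_n=n-2\pi ik/\lm_n$ converge to a limit $\zt_\infty\in\C$.
\end{itemize}
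\end{lemma}
\begin{proof}
Part~(a) follows by applying Lemma~\ref{lem-extend} twice. Choose representative homomorphisms with $\rho_n\to\rho_\infty$, and put $\xi_n=\xi(\rho_n)$. We first show that the matrices $W_n=\exp(n\xi_n)$ are bounded.

Suppose that homomorphisms $\phi_n$ converge to an irreducible one, and that the conjugates $g_n\phi_ng_n^{-1}$ are bounded on each group element. Then the sequence $(g_n)$ is bounded, because by Burnside's theorem the image of the limit spans the matrix algebra. Now $\rho_\infty$ is discrete and faithful, so it is irreducible on $\Pi_0$, and on $\Pi_1$ when that group is present. By~(a), some conjugates $g_n(\Phi_{-n}\rho_n)g_n^{-1}$ converge. As $\Phi_{-n}\rho_n=\rho_n$ on $\Pi_0$, the elements $g_n$ are bounded. The homomorphisms $\Phi_{-n}\rho_n$ are therefore bounded themselves. In the nonseparating case, evaluation on $\tau$ shows that $(W_n)$ is bounded. In the separating case we reach the same conclusion by applying the above principle to $\Pi_1$.

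Next, we have
\[ W_n=\cosh(n\lm_n/2)+2\lm_n^{-1}\sinh(n\lm_n/2)\,\xi_n. \]
The trace is bounded, so $\Re\lm_n\to 0$. Lemma~\ref{lem-bers} gives $|\lm_n|^2\leq 2\ell_\gm(x)\Re\lm_n$, so $\lm_n\to 0$. As $\rho_\infty$ is faithful, this proves~(b).

By Remark~\ref{rem-parabolic}, the matrices $\xi_n$ have a nonzero limit. The traceless part of $W_n$ is bounded, so $\sinh(n\lm_n/2)=O(|\lm_n|)$. This means that
\[ n-\zt_n=2\pi ik_n/\lm_n \]
for some integers $k_n$ and some bounded sequence $(\zt_n)$. Clearly $k_n\neq 0$ for large $n$. Taking imaginary parts and using Lemma~\ref{lem-bers} again, we get
\[ |\Im\zt_n|=2\pi|k_n|\Re(1/\lm_n)\geq\pi|k_n|/\ell_\gm(x). \]
Thus $(k_n)$ is bounded, and~(c) follows on passing to a further subsequence.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-symmetry}]
The ideal $\CI$ is preserved by complex conjugation, which exchanges $V'$ and $V''$ on the diagonal. It is therefore enough to treat $V''$. Fix $(x,y)\in\CT^\circ\tm\ov{\CT}{}^\circ$, and use the notation of Lemma~\ref{lem-limit}. We will show that the holomorphic function $\dl_{V''}P[u]$ vanishes at $(x,T^ny)$ for some $n$. This suffices, because the connected manifold $\CT^\circ\tm\ov{\CT}{}^\circ$ is not a countable union of proper analytic subsets.

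By~\eqref{eq-period} we have $\Phi_{-\zt_n}\rho_n=\rho'_n$, and so $\Phi_{-\zt_\infty}\rho_\infty=\rho'_\infty$. On a neighbourhood of the point $p_\infty=(\rho_\infty,\zt_\infty,0)$ in $\CX\tm\C\tm\C$, we can thus define a holomorphic map to $\CT^\circ\tm\ov{\CT}{}^\circ\tm\C\tm\C$ by
\[ \Psi(\rho,\zt,\nu)=\left(q_1(\rho),\;\;q_2(\Phi_{-\zt}\rho),\;\;
   \Lambda(\rho)-\Bigl(\frac{2\pi ik\nu}{1-\zt\nu}\Bigr)^2,\;\;\nu\right). \]
Here $q_1$ and $q_2$ come from Lemma~\ref{lem-extend}, and $\Lambda$ comes from Remark~\ref{rem-parabolic}. The points $p_n=(\rho_n,\zt_n,1/n)$ are distinct, they converge to $p_\infty$, and $\Psi(p_n)=(x,y,0,1/n)$ for large $n$.

We next describe $\Psi$ near $p_n$. The third component has nonzero derivative with respect to $\zt$, and it vanishes on the hypersurface $H$ given by
\[ \zt=1/\nu-2\pi ik/\ell_\gm(\rho). \]
We use $\rho$ and $\ep=1/\nu-n$ as coordinates on $H$. Equation~\eqref{eq-period} shows that $\Phi_{-\zt}\rho=T^{-n}\Phi_{-\ep}\rho$ there. The first two components of $\Psi|_H$ are therefore given by $(1\tm T^{-n})E_\ep(\rho)$, where
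\[ E_\ep(\rho)=(\pr_1\rho,\;\pr_2\Phi_{-\ep}\rho). \]
As $E_0$ is the identity, $\Psi$ is a local biholomorphism at $p_n$. Note also that
\begin{equation}\label{eq-E}
 u\circ E_\ep^{-1}=u+\ep\,V''u+O(\ep^2).
\end{equation}

Let $J$ be the Jacobian determinant of $\Psi$, in coordinates near $p_\infty$. Use $\Psi$ to pull back the functions $z_i$ and $\ov{z}_i$, and the vector fields $\partial_i$ and $\ov{\partial}_i$. These vector fields become holomorphic after multiplication by $J$. We can use them to evaluate $P$ on the functions $(\rho,\zt,\nu)\mapsto u_\al(\rho)$. The result is a function $F$ such that $J^NF$ is holomorphic near $p_\infty$, for some $N$.

Put $C=\Psi^{-1}(\{(x,y,0)\}\tm\C)$. Near $p_n$, this is a smooth curve in $H$ with parameter $\ep$. The pulled back vector fields are tangent to $H$ and to the level sets of $\nu$, and the algebraic coordinates are invariant under $1\tm T^n$. Thus, on this curve we have
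\begin{equation}\label{eq-F}
 F=P[u\circ E_\ep^{-1}](x,T^ny).
\end{equation}
In particular $F(p_n)=0$, because $P\in\CI$. The points $p_n$ therefore lie in the analytic set $C\cap\{J^NF=0\}$. They accumulate at $p_\infty$, so only finitely many of them can be isolated points of that set. For any other $n$, the function $F$ vanishes identically on $C$ near $p_n$. We now differentiate~\eqref{eq-F} at $\ep=0$ and use~\eqref{eq-E}, to get $\dl_{V''}P[u](x,T^ny)=0$.
\end{proof}

\subsection{Linear equations}

\begin{proposition}\label{prop-linear}
Let $L=\sum_Ic_I\partial^I$ be a linear differential operator with continuous complex coefficients on an open set $\Omega\subseteq\CT^\circ$. If $L(\ell_\gm^2)=0$ for every simple curve $\gm$, then $L=0$.
\end{proposition}
\begin{proof}
Suppose that $L\neq 0$, let $r$ be its order, and let $S_x$ be its symbol of order $r$ at $x$. We will show that $S_x(d\ell_\gm)=0$ for all $x\in\Omega$ and all simple $\gm$. Fact~(T4) then gives $S_x=0$ for all $x$, which is a contradiction.

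Fix $\gm$, and choose a simple curve $\dl$ that crosses it essentially. Let $l(x,t)$ be half the length of $\dl$ after twisting $x$ through a distance $t$ along $\gm$. The twisted holonomy of $\dl$ is a product of matrices that are independent of $t$ with matrices of the form $\exp(\pm t\xi/\ell_\gm)$. We therefore have a finite sum
\[ 2\cosh l(x,t)=\sum_{j\leq h}a_j(x)e^{jt/2}, \]
where the $a_j$ are real analytic on $\CT$, and $a_h$ is not identically zero. Put $s=\ell_\gm/2$. The function $l_n(x)=l(x,2ns(x))$ is half the length of the simple curve $T^{-n}\dl$. These curves are distinct, so $l_n(x)\to\infty$, and so $h>0$.

Near any point where $a_h\neq 0$, and for large $t$, we can now write
\[ l(x,t)=ht/2+c(x)+R(x,e^{-t/2}). \]
Here $c=\log a_h$, and $R(x,E)$ is real analytic near $E=0$, with $R(x,0)=0$. The function $R$ cannot vanish identically. If it did, then we would have $\cosh l(x,t)=\cosh(ht/2+c(x))$ for all real $t$, so $\dl$ would have length zero for some $t$. Thus $R(x,E)=b(x)E^k+O(E^{k+1})$ for some $k\geq 1$ and some real analytic function $b$ that is not identically zero. This gives
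\[ l_n^2=(hns+c)^2+2(hns+c)\,b\,e^{-kns}+\eta_n, \]
where the derivatives of $\eta_n$ of order at most $r$ are $O(n^{r+1}e^{-(k+1)ns})$ at each point. Applying $L$ and evaluating at a point $x$, we obtain
\[ 0=Q(n)+e^{-kns}\left(2hsb\,(-k)^r\,S_x(ds)\,n^{r+1}+O(n^r)\right), \]
where $Q$ is a polynomial. Letting $n\to\infty$, we see first that $Q=0$, and then that $b(x)S_x(ds)=0$. Thus $S_x(d\ell_\gm)$ vanishes on a dense subset of $\Omega$, and so vanishes everywhere.
\end{proof}

\section{Classifying the equations}\label{sec-classify}

\subsection{The K\"ahler condition is the only one}

\begin{theorem}\label{thm-main}
An element $P\in\CP$ satisfies $P[u]=0$ if and only if $P[u\circ G]=0$ for every admissible map $G$.
\end{theorem}

One direction is clear, because the identity map is admissible. We prove the other after three lemmas.

Choose $\al_1,\dotsc,\al_{2d}\in\Pi$ such that the functions $u_{\al_a}$ are local coordinates somewhere in $\CT$. Let $\Delta\in\CP$ be the element that computes their Jacobian determinant with respect to $(z,\ov{z})$, so $\Delta[u]$ is nonzero on a dense open set. Put $\CP_\Delta=\CP[\Delta^{-1}]$, and let $\CI_\Delta$ be the ideal of elements $P\in\CP_\Delta$ with $P[u]=0$.

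Let $G$ be admissible, and work on the set where $\Delta[u\circ G]\neq 0$. The Poisson bracket for $G^*\om$ satisfies $\{u_\al\circ G,u_\bt\circ G\}_G=\{u_\al,u_\bt\}\circ G$. By~(T3) and the chain rule, there are elements $B_{ij}\in\CP_\Delta$, independent of $G$, such that
\begin{equation}\label{eq-B}
 \{z_i,\ov{z}_j\}_G=B_{ij}[u\circ G].
\end{equation}
As $G^*\om$ has type $(1,1)$, the brackets $\{z_i,z_j\}_G$ and $\{\ov{z}_i,\ov{z}_j\}_G$ are zero. The Hamiltonian vector field of a complex-valued function $H$ is therefore $V'_H+V''_H$, where
\[ V'_H=\sum_{i,j}B_{ij}[u\circ G]\,(\ov{\partial}_jH)\,\partial_i,\qquad
   V''_H=-\sum_{i,j}B_{ij}[u\circ G]\,(\partial_iH)\,\ov{\partial}_j. \]
The Leibniz rule now associates to each $P\in\CP_\Delta$ elements $D'_KP,D''_KP\in\CP_\Delta$, almost all zero, such that for all $G$ and $H$ we have
\begin{equation}\label{eq-D}
 \dl_{V'_H}P[u\circ G]=\sum_K(D'_KP)[u\circ G]\;\partial^KH,\qquad
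 \dl_{V''_H}P[u\circ G]=\sum_K(D''_KP)[u\circ G]\;\partial^KH.
\end{equation}

\begin{lemma}\label{lem-stable}
The operators $D'_K$ and $D''_K$ preserve $\CI_\Delta$.
\end{lemma}
\begin{proof}
Take $P\in\CI_\Delta$. Proposition~\ref{prop-symmetry} applies to the numerator of $P$, and hence to $P$ itself. Now use~\eqref{eq-D} with $G=1$ and $H=\ell_\gm^2$, together with Remark~\ref{rem-hamiltonian}. We find that the operators $\sum_K(D'_KP)[u]\,\partial^K$ and $\sum_K(D''_KP)[u]\,\partial^K$ annihilate $\ell_\gm^2$ for every simple $\gm$. By Proposition~\ref{prop-linear}, all their coefficients are zero.
\end{proof}

Fix a point $p\in\CT^\circ$. We call a germ $G$ of an admissible map at $p$ \emph{good} if $P[u\circ G](p)=0$ for all $P\in\CI$.

\begin{lemma}\label{lem-family}
Let $(G_t)$ be a real analytic family of admissible germs at $p$, indexed by an interval. If some $G_{t_0}$ is good, then every $G_t$ is good.
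\end{lemma}
\begin{proof}
By~(T1) we can choose the $\al_a$ so that $\Delta[u\circ G_t](p)\neq 0$ for $t$ near $t_0$. For $P\in\CP_\Delta$ we then put $\phi_P(t)=P[u\circ G_t](p)$.

Let $Y_t$ be the real vector field such that $\frac{d}{dt}(f\circ G_t)=Y_t(f\circ G_t)$ for all functions $f$. Let $\theta_t$ be the contraction of $Y_t$ with $G_t^*\om$. Then $d\theta_t=\frac{d}{dt}G_t^*\om$, which has type $(1,1)$. It follows that the $(1,0)$ part of $\theta_t$ is $\partial$-closed, and so is $\partial$-exact near $p$, with a primitive that depends analytically on $t$. The $(0,1)$ part is its conjugate. We therefore have $Y_t=V''_{H_t}+V'_{\ov{H}_t}$ for a suitable analytic family of functions $H_t$. Now~\eqref{eq-D} gives
\[ \phi_P'(t)=\sum_K\left(\phi_{D''_KP}(t)\,\partial^KH_t(p)+\phi_{D'_KP}(t)\,\partial^K\ov{H}_t(p)\right). \]
By assumption, $\phi_P(t_0)=0$ for all $P\in\CI_\Delta$. Using this formula and Lemma~\ref{lem-stable}, we see by induction on $j$ that $\phi_P^{(j)}(t_0)=0$ for all $P\in\CI_\Delta$ and all $j$. If $P\in\CI$ then $\phi_P$ is analytic on the whole interval, so it is zero.
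\end{proof}

\begin{lemma}\label{lem-connected}
Every admissible germ $G$ at $p$ can be joined to the identity by a finite chain of real analytic families of admissible germs.
\end{lemma}
\begin{proof}
We use Moser's method. The forms $\om_t=(1-t)\om+tG^*\om$ are K\"ahler for $0\leq t\leq 1$. Write $G^*\om-\om=d\theta$, where $\theta$ is real analytic and vanishes at $p$. Let $K_t$ be the flow of the time-dependent vector field whose contraction with $\om_t$ is $-\theta$. This fixes $p$ and satisfies $K_t^*\om_t=\om$. The germs $F_t=K_t^{-1}$ are therefore admissible, and they join the identity to a germ $F_1$ with $F_1^*\om=G^*\om$.

We now have $G=S\circ F_1$, where $S$ preserves $\om$. It will suffice to join $S$ to the identity through germs that preserve $\om$. By~(T2) we can regard $\CT$ as a convex open subset of a symplectic vector space, and take $p$ as the origin. Translations join $S$ to a germ $S_0$ that fixes the origin. The germs $v\mapsto S_0(tv)/t$ join $S_0$ to its derivative. Finally, the group $Sp_{2d}(\R)$ is connected.
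\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
The identity germ is good by definition. Lemmas~\ref{lem-family} and~\ref{lem-connected} show that every admissible germ, at every point of $\CT^\circ$, is good.
\end{proof}

\subsection{Lengths, metrics and accessory parameters}

\begin{definition}
Let $f_1,\dotsc,f_k$ be real analytic functions, with complex values, on a connected open subset of $\CT^\circ$. They are \emph{differentially independent} if all the functions $\partial^If_j$ are algebraically independent over $\C(z,\ov{z})$. A single function that fails to be differentially independent is \emph{differentially algebraic}. We write $N_f(r)$ for the transcendence degree over $\C(z,\ov{z})$ of the field generated by the $\partial^If_j$ with $|I|\leq r$.
\end{definition}

A theorem of Kolchin~\cite[Chapter II, Section 12]{ko} says that
\begin{equation}\label{eq-kolchin}
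 N_f(r)=\mu\binom{r+2d}{2d}+O(r^{2d-1}),
\end{equation}
where $\mu$ is the largest size of a differentially independent subset of $\{f_1,\dotsc,f_k\}$.

\begin{corollary}\label{cor-independent}
Write $\om=\frac{i}{2}\sum_{j,k}h_{jk}\,dz_j\wedge d\ov{z}_k$, and suppose that $\ell_\al$ is nonconstant. Then $u_\al$ and $h_{11}$ are differentially independent, and so are $\ell_\al$ and $h_{11}$.
\end{corollary}
\begin{proof}
Let $h_{jk}^G$ denote the coefficients of $G^*\om$. Up to a constant factor and transposition, the matrix $(h^G_{jk})$ is inverse to the matrix in~\eqref{eq-B}. Thus $h^G_{11}$ is given by a fixed rational expression in the derivatives of $u\circ G$, whose denominator is nonzero on a dense set. Suppose that $Q$ is a polynomial relation between $z$, $\ov{z}$ and the derivatives of $u_\al$ and $h_{11}$. After clearing denominators we can apply Theorem~\ref{thm-main}. It shows that the pair $(u_\al\circ G,h^G_{11})$ also satisfies $Q$, for every admissible $G$.

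Now take any $p\in\CT^\circ$. Let $h$ be a positive real analytic germ at $p$. Let $f$ be a real analytic real-valued germ such that $df(p)\neq 0$ and $f(p)=u_\al(p')$ for some point $p'$ with $du_\al(p')\neq 0$. We claim that $(f,h)=(u_\al\circ G,h^G_{11})$ for some admissible $G$. Integrating a power series term by term gives a real function $K$, divisible by $|z_1-z_1(p)|^2$, with $\partial_1\ov{\partial}_1K=h$. Then $K+\sum_{j>1}|z_j|^2$ is the potential of a K\"ahler form $\om_1$ near $p$, whose first coefficient is $h$. Any function with nonzero differential can be taken as the first member of a system of Darboux coordinates. We do this for $(\om_1,f)$ at $p$ and for $(\om,u_\al)$ at $p'$, and let $G$ match up the two systems. This proves the claim.

The points $p$ and the jets of such pairs $(f,h)$ fill an open subset of the space of real jets, so $Q=0$. For the last statement, note that $u_\al=2+2\cosh\ell_\al$. The functions $N(r)$ for the pairs $(u_\al,h_{11})$ and $(\ell_\al,h_{11})$ therefore differ by at most one, and we can use~\eqref{eq-kolchin}.
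\end{proof}

Now take $g=0$, with finite punctures $z_1,\dotsc,z_d$, $z_{d+1}=0$ and $z_{d+2}=1$. The inverse of the uniformizing map is a ratio of solutions of an equation
\[ y''(w)+\frac{1}{2}\sum_{j=1}^{d+2}\left(\frac{1}{2(w-z_j)^2}+\frac{c_j}{w-z_j}\right)y(w)=0. \]
The functions $c_1,\dotsc,c_d$ are Poincar\'e's accessory parameters.

\begin{corollary}\label{cor-accessory}
No local K\"ahler potential for the Weil--Petersson metric is differentially algebraic. When $g=0$, none of $c_1,\dotsc,c_d$ is differentially algebraic.
\end{corollary}
\begin{proof}
If $f$ is differentially algebraic then so is each derivative of $f$, by~\eqref{eq-kolchin}. For a potential $K$, the function $\partial_1\ov{\partial}_1K$ is a nonzero constant multiple of $h_{11}$. Zograf and Takhtajan~\cite{zota} proved that $\ov{\partial}_kc_j$ is a nonzero constant multiple of $h_{jk}$. Both claims thus follow from Corollary~\ref{cor-independent}, after reordering the coordinates if necessary.
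\end{proof}

\subsection{Closed forms}\label{sec-closed}

We now spell out which formulae are excluded. The counting argument below goes back to Ostrowski~\cite{os}.

\begin{proposition}\label{prop-closed}
Every holomorphic or antiholomorphic function on a connected open subset of $\CT^\circ$ is differentially algebraic. If $f_1,\dotsc,f_k$ are differentially algebraic, then so is any analytic function $f$ of one of the following kinds.
\begin{itemize}
\item[(a)] $f$ is algebraic over the field generated by $z$, $\ov{z}$ and the derivatives of the $f_j$.
\item[(b)] Some derivative of $f$ is equal to $f_1$.
\item[(c)] $f=\phi(f_1,\dotsc,f_k)$, where $k<2d$ and $\phi$ is an arbitrary holomorphic function.
\item[(d)] $f=\phi(f_1,\dotsc,f_k)$, where $k$ is arbitrary, and $\phi$ is a holomorphic function whose derivatives generate a field of finite transcendence degree.
\end{itemize}
\end{proposition}
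\begin{proof}
The first claim follows from the Cauchy--Riemann equations, and~(b) is immediate. For the rest, by~\eqref{eq-kolchin} we need only check that $N_f(r)=O(r^{2d-1})$. This is clear in case~(a). In the other two cases, the derivatives of $f$ of order at most $r$ are polynomials in the corresponding derivatives of the $f_j$ and the functions $(\partial^K\phi)(f_1,\dotsc,f_k)$ with $|K|\leq r$. The latter contribute $O(r^k)$ to the transcendence degree in case~(c), and $O(1)$ in case~(d).
\end{proof}

Thus, one may start from all holomorphic functions on Teichm\"uller space, such as periods and theta constants, together with their conjugates. One may then use algebra, differentiation, integration and any analytic functions of fewer than $2d$ variables. No finite number of such steps will produce a nonconstant geodesic length, a Weil--Petersson potential or an accessory parameter.

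\section{The cromulent family}\label{sec-cromulent}

\subsection{Preliminaries}

For $a\in(0,1)$, Strickland's surface $PX(a)$ is the curve
\[ w^2=z(z^2-a^2)(z^2-a^{-2}). \]
For $b\in(0,1)$, his surface $HX(b)$ is assembled from sixteen copies of a hyperbolic quadrilateral $Q$. He shows that for each $b$ there is a unique $a=a(b)$ such that $PX(a)$ and $HX(b)$ are isomorphic as \emph{cromulent surfaces}, that is, compatibly with their symmetries and marked points. We need only the following facts from~\cite[Sections 4.4, 5.1 and 8.1]{st}.
\begin{itemize}
\item The vertices of $Q$, in cyclic order, are called $v_0,v_{11},v_3,v_6$. The angle at $v_0$ is $\pi/4$, and the other angles are $\pi/2$.
\item The side $v_{11}v_3$ has length $L$ with $\tanh L=b$, and the side $v_0v_{11}$ has length $L'$ with $\sinh L'=1/b$.
\item There is a conformal map from $Q$ to a quadrant of the unit disc that sends $v_0,v_{11},v_3,v_6$ to $0,a,1,i$.
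\end{itemize}
The function $a(b)$ is real analytic, by the analytic dependence on parameters in the Beltrami equation~\cite{ahbe}. We put
\[ \sg=L/\pi,\qquad t=\left(\frac{1-a^2}{1+a^2}\right)^2,\qquad
   \Theta(\sg)=2\arg\frac{\Gamma(1+i\sg)}{\Gamma(\frac{3}{4}+i\sg)}, \]
where the argument is continuous and vanishes at $\sg=0$. Using the map $z\mapsto((1-z^2)/(1+z^2))^2$, we see that $Q$ is conformally a half-plane, with $v_3,v_{11},v_0,v_6$ at $0,t,1,\infty$.

A function of one variable is \emph{differentially algebraic} if it satisfies a nontrivial polynomial equation in the variable, the function and its derivatives. Equivalently, its derivatives generate a field of finite transcendence degree. It is standard that this class is closed under algebraic operations, differentiation, composition and inversion.

\begin{theorem}\label{thm-cromulent}
The function $a(b)$ is not differentially algebraic on any interval.
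\end{theorem}

We will prove this in Section~\ref{sec-holder}, after studying the limit $b\to 0$.

\subsection{The endpoint}

Gamma functions are familiar in the asymptotics of accessory parameters; see~\cite{zz}, for example. Here we need a version with control of all derivatives of the error term.

\begin{proposition}\label{prop-endpoint}
Define
\[ y_0(\sg)=\log 16+\frac{\Theta(\sg)-\arccot(\tanh\pi\sg)}{\sg},\qquad \kp=\tfrac{1}{4}e^{y_0(\sg)}. \]
There is a function $E$ of two variables, real analytic near $(0,0)$, such that for small $\sg>0$ we have
\[ \log t=y_0(\sg)+\kp\,E(\sg,\kp). \]
\end{proposition}
\begin{proof}
Place $Q$, or its mirror image, in the second quadrant of the upper half-plane model, with $v_{11}=i$ and $v_3=ie^{-L}$. Write points of this model as $ie^{iW}$. In the $W$-plane, $Q$ lies in the strip $0\leq\Im W\leq L$, and the side $v_{11}v_3$ is the segment from $0$ to $iL$. The vertex $v_0$ is at $\arctan(\sinh L')=\arccot b$. Let $Q^+$ be the union of $Q$ with the part of the strip where $\Re W\leq 0$. Let $W(s)$ be the conformal map from the upper half-plane to $Q^+$ that sends $0$, $1$ and $\infty$ to the infinite end, $v_0$ and $v_6$ respectively.

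By reflection, $e^{W/\sg}$ is holomorphic at $s=0$, with a simple zero and positive derivative. Thus $e^{iW}$ is $s^{i\sg}$ times a unit there. It maps each of the three boundary intervals into a circle, and has angles $\pi/4$ and $\pi/2$ at $1$ and $\infty$. By Schwarz's classical argument, it is a ratio of solutions of the hypergeometric equation with exponent differences $i\sg$, $1/4$ and $1/2$. Its behaviour at $0$ shows that it is a constant multiple of $s^{i\sg}F_+(s)/F_-(s)$, where
\[ F_\pm(s)={}_2F_1\left(\tfrac{5}{8}\pm\tfrac{i\sg}{2},\;\tfrac{1}{8}\pm\tfrac{i\sg}{2};\;1\pm i\sg;\;s\right). \]
In other words, for some $\kp_1>0$ we have
\[ e^{W/\sg}=\kp_1^{-1}s\,e^{\psi(\sg,s)},\qquad
   \psi(\sg,s)=\frac{1}{i\sg}\log\frac{F_+(s)}{F_-(s)}. \]
Note that $\psi$ is holomorphic near $(0,0)$ and real for real arguments, and that $\psi(\sg,0)=0$.

As $\sg\to 0$, the functions $F_\pm$ converge uniformly on $[0,1]$ to the same positive function. For small $\sg$ we can thus use the principal logarithm on that whole interval. Gauss's formula and the duplication formula give
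\[ F_\pm(1)=\frac{\Gamma(\frac14)}{2^{1/4}\sqrt{\pi}}\cdot
   \frac{2^{\pm i\sg}\,\Gamma(1\pm i\sg)}{\Gamma(\frac34\pm i\sg)}. \]
It follows that $\psi(\sg,1)=\log 4+\Theta(\sg)/\sg$. As $W(1)=\arccot b$, we conclude that $\kp_1=\kp$. In particular, $\kp_1\to 0$ as $\sg\to 0$.

We now see that $Q$ corresponds to the upper half of the $s$-plane with a small Jordan domain $D$ removed. Here $D$ is the neighbourhood of $0$ defined by $|s\,e^{\psi(\sg,s)}|<\kp$. We look for a conformal map from $\{|\eta|>1\}$ to the exterior of $D$ of the form
\[ s(\eta)=\kp\,\eta\,e^{h(\eta)},\qquad h(\eta)=\sum_{j\geq 0}h_j\eta^{-j}, \]
where $(h_j)$ lies in the real Banach space $\ell^1$. The boundary condition is
\[ \Re\left(h(\eta)+\psi(\sg,\kp\,\eta\,e^{h(\eta)})\right)=0\qquad(|\eta|=1). \]
Regard $\sg$ and $\kp$ as independent real parameters for the moment. The left hand side is then an analytic function of $(\sg,\kp,h)$, with values in the space of absolutely convergent cosine series. When $\kp=0$ it is the linear isomorphism $h\mapsto\Re h$. The implicit function theorem gives a solution $h$ that is analytic in $(\sg,\kp)$ near $(0,0)$, and that vanishes when $\kp=0$. For small $\kp>0$, the resulting function $s(\eta)$ maps the unit circle to $\partial D$ with degree one, and its only pole is a simple one at $\infty$. By the argument principle, it is the required conformal map.

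In the coordinate $\eta$, the vertices $v_3,v_{11},v_0,v_6$ lie at $-1,1,1/\mu,\infty$, where $s(1/\mu)=1$. This last equation says that $\mu=\kp\exp(\sum_jh_j\mu^j)$. Thus $\mu/\kp$ is analytic in $(\sg,\kp)$, and is equal to $1$ when $\kp=0$. Finally, the map $\eta\mapsto(\eta+1)^2/(4\eta)$ sends our domain to the upper half-plane, with $v_3,v_{11},v_6$ going to $0,1,\infty$. It must send $v_0$ to $1/t$, so $t=4\mu/(1+\mu)^2$. The claim follows on taking logarithms.
\end{proof}

\begin{remark}
If we drop the error term, we get $a\simeq 0.990$ when $b=0.3$, and $a\simeq 0.923$ when $b=0.4$. These agree with the values plotted in~\cite{st}.
\end{remark}

\subsection{H\"older's argument}\label{sec-holder}

The next lemma is a variant of H\"older's theorem~\cite{ho}, and we use the same idea to prove it.

\begin{lemma}\label{lem-holder}
The function $\Theta$ is not differentially algebraic.
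\end{lemma}
\begin{proof}
Suppose that it is. Then the same holds for
\[ R(s)=e^{i\Theta(-is)}=\frac{\Gamma(1+s)\,\Gamma(\frac34-s)}{\Gamma(1-s)\,\Gamma(\frac34+s)}, \]
and for $f=R'/R$. We have $f(s+1)=f(s)+r(s)$, where
\[ r(s)=\frac{1}{s}+\frac{1}{s+1}-\frac{1}{s+1/4}-\frac{1}{s+3/4}. \]
For some $N$, the ideal of relations between $f,f',\dotsc,f^{(N)}$ in $\C(s)[Y_0,\dotsc,Y_N]$ is nonzero. It is preserved by the substitution $\tau$ that sends $s$ to $s+1$ and $Y_j$ to $Y_j+r^{(j)}(s)$. Choose a monic relation $P$ whose leading monomial, in the graded lexicographic order, is as small as possible. Then $\tau P-P$ has only smaller monomials, so $\tau P=P$.

The operators $\partial/\partial Y_j$ commute with $\tau$. By applying them to $P$, we obtain a $\tau$-invariant polynomial $\sum_jc_jY_j+e$ of degree exactly one. The $c_j$ are periodic rational functions, so they are constant, and
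\[ \sum_jc_jr^{(j)}(s)=e(s)-e(s+1). \]
Let $j$ be the largest index with $c_j\neq 0$. Take the coefficient of $(s-n)^{-j-1}$ in the partial fraction expansion of each side, and sum over $n\in\Z$. The right hand side gives zero, but the left hand side gives $2(-1)^jj!\,c_j$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-cromulent}]
If $a(b)$ is differentially algebraic on some interval, then by analyticity it is so on all of $(0,1)$. The function $y(\sg)=\log t$ then satisfies a nontrivial polynomial equation $P(\sg,y,y',\dotsc,y^{(N)})=0$.

The function $y_0$ is meromorphic at $\sg=0$, where it has a simple pole with residue $-\pi/2$. By Proposition~\ref{prop-endpoint}, every derivative of $y-y_0$ is $O(e^{-1/\sg})$ as $\sg$ decreases to $0$. It follows that $P(\sg,y_0,\dotsc,y_0^{(N)})$ tends to zero faster than any power of $\sg$. This function is meromorphic at $0$, so it vanishes identically. Thus $y_0$ is differentially algebraic, and therefore so is $\Theta$. This contradicts Lemma~\ref{lem-holder}.
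\end{proof}

\begin{corollary}\label{cor-families}
Let $(X_c)$ be a family of cromulent surfaces, indexed by an interval. Suppose that $X_c\simeq PX(a_c)\simeq HX(b_c)$, where $a_c$ and $b_c$ are nonconstant real analytic functions of $c$. Then at least one of these two functions is not differentially algebraic.
\end{corollary}
\begin{proof}
Otherwise we could invert $c\mapsto b_c$ on a subinterval and compose with $c\mapsto a_c$, contradicting Theorem~\ref{thm-cromulent}.
\end{proof}

In particular, no family of cromulent surfaces in $S^3$ whose conformal type varies can have both its algebraic parameter and its Fuchsian parameter given by differentially algebraic formulae, however the embeddings are chosen.

\end{document}
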